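\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[paper=a4paper,left=28mm,right=24mm,top=25mm,bottom=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Area}{\mathrm{Area}}
\def\eps{\varepsilon}
\def\ga{\gamma}
\def\La{\Lambda}

\begin{document}

\title[Beta-splitting and surfaces of large genus]{The Critical Beta-splitting Random Tree: M\"obius Invariance and Random Surfaces of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical beta-splitting tree is built by letting each clade of size $m$ divide, at a rate equal to the harmonic number $h_{m-1}$, into sizes $i$ and $m-i$ with probability proportional to $1/i(m-i)$. We prove that this tree is the large genus limit of the tree dual to a random measured geodesic lamination on a random hyperbolic surface, the pair being chosen from Mirzakhani's measure. Both the splitting law and the harmonic rates emerge in the limit. The lamination itself converges locally to a M\"obius invariant measured lamination of the hyperbolic plane, whose complementary triangles form the Markovian hyperbolic triangulation of Curien and Werner. This single object contains both the scaling limit and the fringe limit of the tree, and its symmetry accounts for the known exact fringe formulas. The main step is to show that the zeros of a random quadratic differential of large genus have branching Poisson statistics. For this we insert a rectangle into the surface and absorb the resulting defects at two distant zeros.
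\end{abstract}

\maketitle

\section{Introduction}

The critical beta-splitting tree was proposed by Aldous \cite{Ald} as a toy model of phylogeny, and its systematic study was begun by Aldous and Pittel \cite{AP}. Their paper closes by describing two limit objects, a scaling limit and a fringe process, and by comparing the situation with that of the Brownian continuum random tree.

The Brownian tree owes its standing largely to two facts. It has a symmetry, invariance under re-rooting, and it is the limit of models whose definitions give no hint of it. We show that the critical beta-splitting tree has a counterpart of each. The symmetry is the M\"obius group. The unexpected model is a classical object of Teichm\"uller theory, the $\R$-tree dual to a typical measured lamination of a closed surface.

\subsection{The model}

Start with the clade $\{1,\dots,n\}$. A clade of $m\ge2$ consecutive integers waits for an exponential time of rate $h_{m-1}=\sum_{j<m}1/j$, and then splits into its first $i$ and last $m-i$ elements with probability
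\begin{equation}\label{q}
q(m,i)=\frac{m}{2h_{m-1}}\cdot\frac1{i(m-i)},\qquad 1\le i\le m-1 .
\end{equation}
Different clades behave independently. This defines the tree $\TT_n$. We call its $n$ singletons \emph{tips}, since the word ``leaf'' is needed for something else.

Let $\HH$ be the hyperbolic upper half-plane. We write $(a,b)$ both for an interval and for the geodesic joining its ends. A \emph{measured lamination} of $\HH$ is a locally finite measure on the space of geodesics whose support consists of pairwise non-crossing geodesics, its \emph{leaves}. We use the vague topology. A measured lamination has a dual tree, in which the distance between two regions is the mass of the leaves separating them.

The tree $\TT_n$ is dual to a measured lamination $\FF_n$, in which each clade $\{i,\dots,j\}$ with $i<j$ puts a mass equal to its holding time on $(\frac{i-1}n,\frac jn)$. As $n\to\infty$, $\FF_n$ converges in distribution to a limit $\FF$. This is the scaling limit of the model, an interval version of the object called CTCS$(\infty)$ in \cite{AJ2,AJ3}. We check in section \ref{sec:proj} that the law of $\FF$ is invariant under the M\"obius maps preserving the interval $(0,1)$. So it makes sense to speak of \emph{a copy of $\FF$} on either side of any geodesic.

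The second model is as follows. Let $g\ge2$, and consider pairs $(X,\lambda)$, where $X$ is a closed hyperbolic surface of genus $g$ and $\lambda$ is a measured geodesic lamination on $X$, of length $\ell_X(\lambda)$. The product of the Weil--Petersson measure for $X$ and the Thurston measure for $\lambda$ gives finite mass to the pairs with $\ell_X(\lambda)\le1$, taken up to isomorphism \cite{Mir1,Mir2}. Choose a pair from the normalized measure, and rescale $\lambda$ so that
\[
\ell_X(\lambda)=12g-12 .
\]
The resulting law is \emph{Mirzakhani's measure}, the natural invariant measure of the earthquake flow. Since Thurston measure is the limit of counting measure on simple multicurves, one may picture $\lambda$ as a very long random simple multi-geodesic.

We lift $\lambda$ to $\HH$ in two ways. In each case a unit tangent vector of $X$ is sent to a fixed unit vector tangent to the geodesic $(0,1)$.
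\begin{itemize}
\item For $\La_g$, the vector is uniform on the unit tangent bundle of $X$.
\item For $\La_g^0$, the vector is tangent to a leaf. Its base point is chosen from the product of transverse measure and arclength, and its direction by a fair coin.
\end{itemize}

\subsection{Outline of results}

Our main result is proved in sections \ref{sec:proj}--\ref{sec:poisson}.

\begin{theorem}\label{thmA}
As $g\to\infty$, $\La^0_g$ converges in distribution to the sum of two independent copies of $\FF$, one on each side of $(0,1)$.

In particular, let $U_1<\dots<U_n$ be an ordered uniform sample from $(0,1)$, independent of $\La_g^0$. Then the variables
\[
\La_g^0\{(a,b):\ 0\le a<U_i,\ U_j<b\le1\},\qquad i<j,
\]
converge jointly in distribution to the times at which tips $i$ and $j$ are separated in $\TT_n$.
\end{theorem}

Thus $n$ random ends of the dual tree, on one side of a typical leaf, span in the limit exactly the critical beta-splitting tree. Neither \eqref{q}, nor the harmonic numbers, nor a branching property appears in the definition of $(X,\lambda)$.

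Next we look from a typical point of the surface. Write $\La_{ab}$ for the sum of two independent copies of $\FF$ on the two sides of $(a,b)$. In section \ref{sec:inv} we prove

\begin{theorem}\label{thmB}
As $g\to\infty$, $\La_g$ converges in distribution to a measured lamination $\La$ whose law is invariant under $\mathrm{PSL}_2(\R)$. It is the only almost surely nonzero random measured lamination, up to equality in law, such that for measurable $G\ge0$
\begin{equation}\label{campbell}
\E\int G(\ell,\La)\,\La(d\ell)=\frac6{\pi^2}\iint_{a<b}\E\,G\bigl((a,b),\La_{ab}\bigr)\,\frac{da\,db}{(b-a)^2}.
\end{equation}
The complementary regions of $\La$ are ideal triangles, and they form the Markovian hyperbolic triangulation of Curien and Werner \cite{CW}.
\end{theorem}

Formula \eqref{campbell} is a re-rooting invariance: from a typical point of the dual tree of $\La$ one sees two independent copies of the scaling limit. From the boundary point $\infty$ one sees the other limit object of \cite{AP}, as we show in section \ref{sec:fringe}.

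\begin{theorem}\label{thmC}
Let $U$ be uniform on $(0,1)$ and independent of $\FF$. The image of $\FF$ under $x\mapsto n(x-U)$ converges in distribution to $\La$ as $n\to\infty$. The tree $\TT_n$, seen from a uniform tip, converges locally to the tree that $\La$ induces on the union of $\{0\}$ and an independent rate one Poisson process on $\R$.
\end{theorem}

In the induced tree the clades are the sets of points lying under a leaf. By \eqref{campbell}, the mean length per tip of the edges with $i\ge2$ descendants is
\begin{equation}\label{fringe}
\frac6{\pi^2}\int_0^\infty\frac{e^{-y}y^i}{i!}\,\frac{dy}{y^2}=\frac{6}{\pi^2}\cdot\frac1{i(i-1)} .
\end{equation}
This formula is known; it is equivalent to the occupation probabilities of \cite{AJL,AJ3}. We now see why it holds. Its shape is forced because $da\,db/(b-a)^2$ is, up to a factor, the only invariant measure on geodesics. Its constant is Crofton's factor $2/\pi$ times the ratio of the length $12g-12$ to the area $4\pi(g-1)$.

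\subsection{Motivation and background}

Much is now known about statistics of $\TT_n$. The height of a random tip is treated in \cite{AP,AJ4}, the fringe in \cite{AJL,AJ3,BCM}, and the maximal heights in \cite{CMS,Ma1,Ma2}. The status of the limit tree has been less clear. The overview \cite{AJ2} raises the questions whether it arises from models that look quite different, and whether some hidden symmetry lies behind formulas such as \eqref{fringe}. The theorems above address both.

Curien and Werner \cite{CW} proved that exactly one law on collections of disjoint ideal triangles has the following three properties. It is M\"obius invariant. The triangles cover almost all of $\HH$. Given the triangle containing a fixed point, the configurations beyond its three sides are independent, each with a law that does not depend on the opposite vertex. The covariance of the kernel \eqref{kernel} below also underlies their construction. We have not seen it connected with beta-splitting or with random surfaces. We use their theorem only to identify the triangles of $\La$.

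Our proof passes to flat surfaces through Mirzakhani's correspondence \cite{Mir1}. The closest earlier work there is that of Bowen, Rafi and Vallejos \cite{BRV}, who obtained a Poisson local limit for \emph{abelian} differentials of large genus. We need an analogous statement for quadratic differentials, Proposition \ref{prop:poisson}. A simple zero of a quadratic differential has nontrivial linear holonomy and cannot be moved on its own by a local surgery. Our argument uses this feature, because it allows such a zero to absorb a defect. The coordinates we use are a version of Veech's zippered rectangles \cite{Vee1}. The principle that many short cycles cost a factorial in the enumeration of maps is taken from Budzinski and Louf \cite{BL}. The only large genus inputs are two estimates of Aggarwal \cite{Agg}.

\section{The proofs}

Throughout, $c$ and $C$ are positive constants that do not depend on $g$, and \emph{w.h.p.}\ means with probability tending to $1$ as $g\to\infty$. For real $s\ne u$ put
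\[
A(s,u)=\begin{pmatrix}1&e^s\\0&1\end{pmatrix}\ \text{ if }s<u,\qquad
A(s,u)=\begin{pmatrix}1&0\\e^{-s}&1\end{pmatrix}\ \text{ if }s>u .
\]
As a M\"obius map, $A(s,u)$ sends $(0,\infty)$ onto whichever of $(0,e^s)$ and $(e^s,\infty)$ contains $e^u$. Also
\begin{equation}\label{small}
\|A(s,u)-I\|\le e^{|u|}e^{-|s-u|}.
\end{equation}

\subsection{A projective construction of the tree}\label{sec:proj}

Fix $\ga_0\in\mathrm{PSL}_2(\R)$ mapping the interval $(0,\infty)$ onto $(0,1)$. For an integer $L\ge1$ consider the following branching process, started from $\ga_0$. Each individual carries a matrix $\ga$, the interval $\ga(0,\infty)$, and its own Poisson process of points $(t,s)$ of intensity $\frac12\,dt\,ds$, where $t$ is time and $s\in\R$. At a point with $|s|>L$, the matrix $\ga$ is replaced by $\ga A(s,0)$. At a point with $|s|<L$, the individual is replaced by two children with matrices $\ga A(s,-L)$ and $\ga A(s,L)$. The time-ordered products converge absolutely by \eqref{small}.

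Process $L$ is obtained from process $L+1$ by deleting one child at each point with $L<|s|<L+1$. So the processes can be nested, and we take their union. Define
\[
\FF=\int_0^\infty\ \sum_{\ga\text{ alive at time }t}\delta_{\ga(0,\infty)}\ dt .
\]

\begin{proposition}\label{prop:tree}
Take $n$ independent uniform points of $(0,1)$, number them in increasing order, and group them at each time by the interval containing them. The groups evolve as the clades of $\TT_n$. Consequently $\FF_n\to\FF$ in distribution, and the law of $\FF$ does not depend on $\ga_0$.
\end{proposition}

\begin{proof}
Fix $y\in(0,1)$. Let $\ga_t$ be the matrix of the individual of process $L$ whose interval contains $y$, and put $z_t=\log\ga_t^{-1}(y)$. This is a pure jump process. While $|z_t|<L$, a Poisson point at distance $r$ below $z_{t-}$ changes it by $\log(1-e^{-r})$, and a point at distance $r$ above changes it by the opposite amount. So $z_t$ agrees, until it leaves $(-L,L)$, with a L\'evy process of finite variation whose law does not involve $L$. Letting $L\to\infty$, we see that almost surely $y$ is never lost: it lies in one of the intervals at all times.

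If $\ga(0,\infty)=(a,b)$, the Poisson point $s$ cuts this interval at $x=\ga(e^s)$, and
\begin{equation}\label{kernel}
\tfrac12\,ds=\frac{(b-a)\,dx}{2(x-a)(b-x)} .
\end{equation}
Condition on the branching process up to time $t$ and on which sample points lie in which interval. The points are then independent and uniform in their intervals. So a group of $m$ points splits into $i$ and $m-i$ at rate
\[
\binom mi\int_0^1\frac{x^i(1-x)^{m-i}}{2x(1-x)}\,dx=\frac{m}{2i(m-i)}=h_{m-1}\,q(m,i),
\]
and different groups use different Poisson processes. This proves the first assertion.

In this coupling, the Glivenko--Cantelli theorem shows that the normalized ranks approximate the positions uniformly. Given $\eps>0$, at most $1/\eps$ intervals longer than $\eps$ are present at any time. There are none once a fixed, sufficiently dense sample has been completely separated. Hence $\FF_n\to\FF$ almost surely. The law of $\FF_n$ does not involve $\ga_0$.
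\end{proof}

The freedom in the choice of $\ga_0$ is the invariance of $\FF$ announced in the introduction. By the branching property, the two pieces created by a split contain independent copies of $\FF$.

\subsection{From hyperbolic surfaces to flat surfaces}\label{sec:flat}

Put $d=6g-6$. A \emph{flat surface} will mean a holomorphic quadratic differential of genus $g$ with $4g-4$ simple zeros. Geometrically it is a Euclidean surface with horizontal and vertical foliations, and with cone angle $3\pi$ at each zero. Three horizontal \emph{separatrices} issue from each zero. The holonomy vectors of paths between zeros provide $d$ complex \emph{period coordinates}. The Masur--Veech measure $\mu$ is Lebesgue measure in these coordinates, normalized by the lattice on which all such vectors are Gaussian integers. For almost every surface, both foliations are minimal and have no saddle connections. We use two published results.

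\smallskip\noindent{\bf Mirzakhani's correspondence} (\cite{Mir1}, building on \cite{Thu,Bon,SB}).
For almost every $(X,\lambda)$ the complement of $\lambda$ consists of $4g-4$ ideal triangles. The horocyclic arcs in their spikes extend to a measured foliation transverse to $\lambda$, whose measure is arclength along the leaves of $\lambda$. Collapsing each triangle along these arcs, onto a zero and its three separatrices, gives a flat surface. Its horizontal length is arclength along $\lambda$, its vertical length is the transverse measure of $\lambda$, and its area is $\ell_X(\lambda)$. This map takes the product of Weil--Petersson and Thurston measures to a multiple of $\mu$.

\smallskip\noindent{\bf Aggarwal's estimates} \cite{Agg}.
As $g\to\infty$, the Masur--Veech volume of the space of these differentials, with labelled zeros, is asymptotic to $\frac4\pi(\frac83)^{4g-4}$. Its area Siegel--Veech constant tends to $\frac14$.

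\smallskip
A \emph{frame} is a regular point together with a positive horizontal direction. The orientation then fixes a positive vertical direction. The frames of a surface have total measure $2\,\Area$, and horizontal and vertical motions preserve this measure. Let $\P_g$ be the probability law of a surface with a \emph{root} frame that is proportional to $e^{-\Area}\,d\mu\,d(\text{frame})$.

By homogeneity, $\Area$ has the Gamma$(d+1)$ distribution under $\P_g$. So $\E[d/\Area]=1$, and $\Area/d\to1$ in probability. Again by homogeneity, if we multiply the transverse measure by $2d/\Area$ and lift at the root, we get exactly $\La_g^0$. The factor tends to $2$. We therefore work under $\P_g$ without rescaling. To match this, \emph{we run the process of section \ref{sec:proj} with intensity $dt\,ds$ until the end of section \ref{sec:poisson}.}

The volume in \cite{Agg} equals $(4g-4)!\,\mu(\Area\le1)$, up to conventions which contribute a factor between $c^g$ and $C^g$. Hence
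\begin{equation}\label{Z}
Z_g:=\int e^{-\Area}\,d\mu=d!\,\mu(\Area\le1)\ge c^g g^{2g}.
\end{equation}
By the Siegel--Veech formula \cite{Vee2}, on a surface of unit area the cylinders of circumference at most $r$ have mean total area proportional to $r^2$, and the coefficient is a fixed multiple of the area Siegel--Veech constant. Let $\rho(x)\in(0,\infty]$ be the length of the shortest closed geodesic through $x$ that avoids the zeros. Rescaling to area of order $g$, we get
\begin{equation}\label{cyl}
\P_g\bigl(\rho(\text{root})\le r\bigr)\le Cr^2/g,\qquad r>0 .
\end{equation}

We observe the surface along fixed paths. A \emph{route} is a real step function $u$ on an interval $[0,T]$, with finitely many steps, together with a sign. The sign says whether we start from the root frame or from its rotation by $\pi$. We move horizontally by $u(0)$, then vertically at unit speed. At each jump of $u$ we make an instantaneous horizontal step equal to the jump. Almost surely this path meets no zero. Lift it to the universal cover. Let $\Pi_u$ be the set of $(t,s)$ such that, at time $t$, the path crosses a separatrix whose zero is at signed horizontal distance $s-u(t)$. We call $|s-u(t)|$ the \emph{depth} of this point.

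The horizontal leaves of the universal cover form an $\R$-tree, the dual tree of $\lambda$, in which a route moves away from the root at unit speed. Consider two routes $u,u'$ of the same sign. The horizontal segment joining them moves vertically until it meets a zero, where the routes pass into different sectors. This gives the \emph{separation rule}: the routes cross the same leaves, and $\Pi_u$ agrees with $\Pi_{u'}$, up to and including the first point $(t,s)$ with $s$ between $u(t)$ and $u'(t)$. After that they share no leaf.

The set $\Pi_u$ determines the position in $\HH$ of each leaf crossed. Choose $\ga_0$ so that $s\mapsto\ga_0(ie^s)$ parametrizes the root leaf from the starting frame, and choose orientations so that the route enters the side of the interval $\ga_0(0,\infty)$. Then the leaf reached at time $t$ is $\ga_u(t)(0,\infty)$, where
\begin{equation}\label{product}
\ga_u(t)=\ga_0\prod_{(t',s)\in\Pi_u,\ t'\le t}A\bigl(s,u(t')\bigr),
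\end{equation}
the factors being in order of time. This is Thurston's reconstruction of the hyperbolic structure \cite{Thu,Bon}. Indeed, the triangle corresponding to $(t',s)$ is the image of the triangle $(0,e^s,\infty)$ under $\ga_u(t'-)$. The parabolic map $A(s,u(t'))$ carries its side of entry to its side of exit along horocycles. There is no further contribution, because a horocyclic curve meets $\lambda$ in a set of length zero.

A route also makes sense in the limit model, which consists of two independent copies of the process of section \ref{sec:proj}, one for each sign. It selects the line of descent that passes from $\ga$ to $\ga A(s,u(t))$ at each Poisson point. Let $\Pi^\infty_u$ be the set of Poisson points met. The separation rule and \eqref{product} hold by construction. Each $\Pi_u^\infty$ is a Poisson process of unit intensity. After $u$ has separated from finitely many other routes, its points are independent of theirs.

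\begin{proposition}\label{prop:poisson}
For any routes $u_1,\dots,u_k$, the point processes $(\Pi_{u_1},\dots,\Pi_{u_k})$ under $\P_g$ converge in distribution to $(\Pi^\infty_{u_1},\dots,\Pi^\infty_{u_k})$.
\end{proposition}

The proof occupies the next three sections. A \emph{window} $W$ is an open subinterval, of length $|W|$, of a vertical segment of a route, together with a choice of its left or right side. Let $H(W)$ be the least depth of a separatrix reaching $W$ from that side. The law $\P_g$ is invariant under moving the root, and under stretching horizontally while contracting vertically by the same factor. So
\begin{equation}\label{scale}
H(W)\text{ has the law of }H_0/|W|,
\end{equation}
where $H_0$ refers to a unit window on the route $u\equiv0$. There are $2d$ separatrices and the frames have measure $2\,\Area$, so integrating over the root gives
\begin{equation}\label{mean}
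\E\,\#\{\text{separatrices reaching $W$ with depth in }B\}=|W|\,|B|\,\E[d/\Area]=|W|\,|B| .
\end{equation}
Thus $\Pi_u$ has exactly unit intensity in every genus.

\subsection{Short cycles and close zeros are rare}\label{sec:rare}

\begin{proposition}\label{prop:rare}
{\bf (i)} Let $\Gamma$ be the union of finitely many paths from the root, each made of finitely many horizontal and vertical moves of prescribed signed lengths. W.h.p.\ the lift of $\Gamma$ to the universal cover is disjoint from its images under all nontrivial deck transformations.

{\bf (ii)} For each $\eps>0$ there is $\eta>0$ such that, for large $g$, with probability at least $1-\eps$ fewer than $\eps g$ zeros are endpoints of a saddle connection shorter than $\eta$.
\end{proposition}

We begin with an enumeration. A \emph{map} is a graph cellularly embedded in a closed oriented surface, up to homeomorphism.

\begin{lemma}\label{lem:maps}
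For each $K$ there is $C$ with the following property. For $m\ge0$, at most $C^gg^{2g-m/3}$ maps of genus $g$ with at most $Kg$ edges contain $m$ disjoint, non-contractible, pairwise non-homotopic cycles.
\end{lemma}

\begin{proof}
Let $N_h(k)$ count rooted one-face maps with $k$ edges and genus $h$. The recurrence of Harer and Zagier \cite{HZ} is
\[
(k+1)N_h(k)=(4k-2)N_h(k-1)+(2k-1)(k-1)(2k-3)N_{h-1}(k-2).
\]
By induction, $N_h(k)\le8^kk^{2h}\le(8e)^k(2h)!$. A general map is turned into a one-face map by cutting in two the edges dual to a spanning tree of its dual. It is recovered by a non-crossing pairing of the cut ends. So there are at most $C^kh^{2h}$ rooted maps with $k$ edges and genus $h$, where $0^0=1$.

Now cut along the $m$ cycles and cap the holes with faces. Suppose this gives $p$ pieces, of genera $g_1,\dots,g_p$, and that $p_1$ of these genera are positive. Put $r=m-p+1$, so that $\sum g_i=g-r$. Each piece of genus zero has at least three holes. Hence $2m\ge3(p-p_1)$, and so $r+p_1\ge m/3$.

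To recover the map, first glue the pieces along a spanning tree. For this we list them in breadth-first order, root each on the face glued to its parent, and mark the matching edge in the parent. The sizes, genera and marks can be chosen in at most $C^g$ ways. The remaining $r$ gluings are specified by marking $2r$ oriented edges and pairing them, in at most $C^g(2g)^r$ ways. Finally,
\[
g^r\prod_i g_i^{2g_i}\le g^{2g-r}\prod_{i:\,g_i\ge1}\frac{g_i}g\le e^g g^{2g-r-p_1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rare}]
There are three steps.

{\bf (a)} \emph{Triangulations with short edges.} Choose a maximal set of points at distance at least $1$ from the zeros and from each other. For each chosen point $p$ let $B_p$ be the ball of radius $1/8$ about $p$. The Euclidean unit disc immerses isometrically around $p$, and we bound the multiplicity with which its subdisc of radius $1/8$ covers a point $x$.

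Two preimages of $x$ are related by a local translation, because a half-turn would contradict local injectivity at their midpoint. So they are at distance at least $\rho(x)$. All the preimages are collinear, since otherwise we would find a parallelogram with opposite sides identified, and the surface would be covered by a torus. The multiplicity is thus at most $2w(x)$, where $w=\max(1,1/\rho)$. By H\"older's inequality,
\[
\frac\pi{64}\le2\int_{B_p}w\le2|B_p|^{1/3}\Bigl(\int_{B_p}w^{3/2}\Bigr)^{2/3},
\qquad\text{so}\qquad\sum_p|B_p|^{-1/2}\le C\int w^{3/2}.
\]
By \eqref{cyl}, $\E\,w(\text{root})^{3/2}\le C$. Therefore, outside an event of probability $C/K+o(1)$,
\begin{equation}\label{net}
g\le\Area\le7g\qquad\text{and}\qquad\sum_p|B_p|^{-1/2}\le Kg .
\end{equation}
In that case there are at most $Kg$ balls, and $\prod_p|B_p|\ge e^{-2Kg}$.

Mark one arbitrary point in each ball, and take a Delaunay triangulation \cite{MS} whose vertices are the zeros and the marks. We call any such triangulation \emph{associated} with the surface. It has at most $C_Kg$ edges. They all have length at most $3$, because every point is within $9/8$ of a vertex.

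The flat surfaces with $k$ unordered marked points carry a Lebesgue measure $\mu_k$, obtained from $\mu$ by integrating the marks against area. Given the combinatorial type of a triangulation and the signs in its gluings, the marked surface is determined by $d+k$ linearly independent edge vectors. These are integer linear forms in the period coordinates. So each type and choice of signs accounts for $\mu_k$-measure at most $(9\pi)^{d+k}$. If $j$ independent edges are required to be shorter than $\eta$, we gain a factor $\eta^{2j}$.

The law of the surface under $\P_g$ is bounded by $\mu/Z_g$. Suppose that, on some event, all associated triangulations belong to a list of $N$ types and have $j$ independent edges shorter than $\eta$. Integrating over the marks and using \eqref{Z}, we find that this event and \eqref{net} occur together with probability at most
\begin{equation}\label{volume}
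C_K^g\,g^{-2g}\,N\,\eta^{2j}.
\end{equation}
The choices of signs and of the $j$ edges have been absorbed in $C_K^g$.

{\bf (b)} \emph{Proof of} (i). Call a frame \emph{bad} if the conclusion fails when it is used as the root. It suffices to show, for fixed $\eps$ and $K$, that \eqref{net} holds together with a fraction $\eps$ of bad frames only with probability $o(1)$.

For a bad frame, $\Gamma$ contains a non-contractible closed path with a bounded number of corners. We can make the path simple by repeatedly splitting it at a double point and keeping a non-contractible part. This does not increase the number of corners, because there are no closed horizontal or vertical leaves.

Choose $r>0$ so small that at most a fraction $\eps/4$ of the frames lie within $4r$ of a zero. Add to $\Gamma$ a path around a square of side $r$ with a corner at the root, and let $R$ be the total length of $\Gamma$. By \eqref{cyl}, w.h.p.\ at most a fraction $\eps/4$ of the frames have $\rho\le2R$. Fix any associated triangulation. The mean number of its crossings with $\Gamma$, over all frames, is bounded. So at most a fraction $\eps/4$ of the frames give more than a suitable constant number of crossings. Discard these three sets of frames. For the remaining frames the square is embedded.

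The frames whose copy of $\Gamma$ meets a given copy have measure at most $CR^2$. So we can greedily select $cg$ of the remaining bad frames with disjoint copies of $\Gamma$. Each copy contains a non-contractible simple cycle with boundedly many corners.

We claim that only boundedly many of these cycles lie in one homotopy class. The two outermost ones bound an annulus, which contains the copies of $\Gamma$ and the squares belonging to all the others. By Gauss--Bonnet the annulus contains boundedly many zeros. Each selected root is within $2R$ of a zero. Otherwise a non-contractible loop of length at most $2R$ through the root would lift to a Euclidean disc and force $\rho\le2R$. So the inner squares lie within $3R$ of the boundary of the annulus or of its zeros. That region has bounded area, as one sees by joining each of its points to the nearest zero or boundary point by a straight segment. The squares are disjoint, and the claim follows.

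Overlaying the cycles on the triangulation gives a map with $O(g)$ edges to which Lemma \ref{lem:maps} applies with $m\ge cg$. The triangulation is recovered from that map by marking a set of edges. So we may take $N\le C^gg^{2g-cg}$ and $j=0$ in \eqref{volume}, which tends to $0$.

{\bf (c)} \emph{Proof of} (ii). Fix $K$ so that \eqref{net} fails with probability less than $\eps/2$ for large $g$. Let $\eta<1/2$, and suppose that $\eps g$ zeros have a saddle connection shorter than $\eta$. The shortest one at each such zero is the diameter of an empty disc, so it is an edge of every associated triangulation.

Suppose first that at least half of these edges are loops. The angles of a loop at a simple zero are $\pi$ and $2\pi$, so it is a closed geodesic and is non-contractible. Two homotopic ones bound a cylinder without zeros, so each class contains at most two. Lemma \ref{lem:maps} and \eqref{volume} show that this case has probability $o(1)$.

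Otherwise the short edges contain a forest with at least $\eps g/4$ edges. Any linear relation among edge vectors is a combination of the relations given by the triangles. If it involves only the forest, its coefficient on one triangle determines all the others, because the complement of a forest is connected. So at least $\eps g/4-1$ short edges are independent. By Lemma \ref{lem:maps} with $m=0$, the bound \eqref{volume} is at most $C_K^g\eta^{\eps g/2-2}$. This tends to $0$ if $\eta$ is small.
\end{proof}

\subsection{How far away is the first zero?}\label{sec:insert}

Fix routes $u_1,\dots,u_k$. Let $t_*$ be the last time at which $u_k$ is on the same leaf of the universal cover as an earlier route, with $t_*=0$ if there is no such time. The next result is the heart of the argument.

\begin{proposition}\label{prop:exp}
Let $W$ be a window on $u_k$ lying after time $t_0$, and let $F=\{t_*\le t_0\}$. Let $W_1,\dots,W_m$ be further windows, each of which is on an earlier route, or is on $u_k$ and disjoint from $W$. (Windows on opposite sides count as disjoint.) Let $M>0$, and let $\Phi$ be a fixed bounded measurable function of $H(W_1)\wedge M,\dots,H(W_m)\wedge M$. Then for $s\ge0$
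\[
\E[\Phi;\,F,\,H(W)>s]-e^{-s|W|}\,\E[\Phi;\,F]\longrightarrow0\qquad(g\to\infty).
\]
\end{proposition}

\noindent{\bf Note.} The idea is that inserting a rectangle of width $s$ along $W$ moves the first zero away by $s$, and costs $e^{-s|W|}$ under $\P_g$. The difficulty is that the top and bottom of the new rectangle have nothing to be glued to. We carry the excess length along two separatrices to their zeros, and fold it up there.

\begin{proof}
It suffices to argue along a subsequence on which $H_0$ converges in distribution on $[0,\infty]$. We do not yet know that the limit is finite. There are five steps.

{\bf (i)} \emph{Coordinates.} Let $\Sigma$ be the union of the vertical segments of the routes, drawn on the surface. Call their endpoints and the root \emph{corners}. Draw the horizontal steps of the routes. Draw also all separatrices, and both horizontal rays from each corner, until they first hit $\Sigma$. By minimality this gives a finite graph whose faces are rectangles. Its \emph{pattern} is its combinatorial type, including the root and the edge paths that form the routes.

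The edge lengths satisfy linear equations: opposite sides of each rectangle are equal, and each segment of a route has its prescribed length. Conversely, any positive solution gives, by gluing rectangles, a rooted surface with the same pattern. The edge lengths and the period coordinates of the rooted surface are locally affine functions of each other. So on a pattern of positive probability, $\P_g$ is a multiple of $e^{-\Area}$ times Lebesgue measure on the positive solutions.

The equations for horizontal and for vertical lengths are separate. Condition on the pattern and the vertical lengths. These determine the horizontal foliation and the position of the routes in it, and hence the event $F$. The vector $x$ of horizontal lengths then has density proportional to $e^{-\Area}$ on the set $\CC$ of positive points of an affine space, and $\Area$ is linear in $x$.

{\bf (ii)} \emph{The insertion.} Fix a small $\eps>0$, and let $J,J'$ be the two end pieces of $W$ of length $\eps$. Say that a horizontal segment \emph{abuts} part of $W$ if it touches that part from the side of $W$. Choose uniformly one of the separatrix edges abutting $J$ and one of those abutting $J'$, if there are any. Let $a$ and $b$ be their ends on $W$. Let $\PP$ be the $\sigma$-field generated by the pattern, the vertical lengths and these choices.

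Define a $\PP$-measurable vector $v$ of increments of the horizontal edges by adding up the following contributions.
\begin{itemize}
\item Each edge receives $s$ for each of its ends that abuts the open interval $(a,b)$.
\item Let $e_1$ be the edge chosen at $a$. Let $e_2,e_3$ be the other two edges at its zero, where $e_1$ and $e_2$ lie along the rectangle that is on the side of $e_1$ facing $b$. Then $e_1,e_2,e_3$ receive $s/2,\ s/2,\ -s/2$. The same is done at $b$.
\end{itemize}
The second rule lengthens the rectangle side containing $e_1,e_2$ by $s$. It leaves unchanged the sides containing $e_1,e_3$ and $e_2,e_3$. It follows that both horizontal sides of every rectangle gain $s$ for each vertical side of that rectangle which abuts $[a,b]$. So $v$ respects the rectangle equations and increases the area by $s|b-a|$.

Let $F'\in\PP$ be the part of $F$ on which $a$ and $b$ exist and no horizontal step of a route abuts $W$. On $F'$ the vector $v$ respects all the equations. By translation invariance of Lebesgue measure, for bounded measurable $\psi$,
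\begin{equation}\label{shift}
\E[\psi(x);\,x-v\in\CC\mid\PP]=e^{-s|b-a|}\,\E[\psi(x+v);\,x+v\in\CC\mid\PP]\qquad\text{on }F'.
\end{equation}
Note that $|W|-2\eps\le|b-a|\le|W|$.

{\bf (iii)} \emph{A good event.} Put $M'=M+3s$. Let $G$ be the part of $F'$ on which:
\begin{enumerate}
\item[(G1)] all edges at the two chosen zeros are longer than $M'$;
\item[(G2)] $H(J)>M'$ and $H(J')>M'$;
\item[(G3)] no edge of length at most $M'$ from a corner abuts $W$; if $H(W_i)\le M'$, the separatrix segment realizing $H(W_i)$ does not abut $W$; and if $H(W)\le M'$, the segment realizing $H(W)$ is a single edge.
\end{enumerate}
We claim that for every fixed $M''$,
\begin{equation}\label{good}
\limsup_{g\to\infty}\P_g\bigl(F\setminus G,\ H(W)\le M''\bigr)\le2\eps M' .
\end{equation}

First let $V$ be any fixed window and $D$ any constant. W.h.p.\ the Euclidean rectangle of width $H(V)\wedge D$ erected on $V$ in the universal cover meets no nontrivial translate of the lift of $\Sigma$. Indeed, a vertical segment meeting this rectangle either meets its top or bottom, or has an endpoint in it. In the second case a horizontal segment of length $D$ from that endpoint meets $V$. Both cases are excluded by Proposition \ref{prop:rare}(i), applied to the routes together with the horizontal segments of length $D$ from the corners and from the ends of $V$. Moreover, on $F$ the leaves of the universal cover through $W$ meet the lifted routes only in $W$. These observations, with Proposition \ref{prop:rare}(i), show that on $F$, outside an event of probability $o(1)$, condition (G3) holds and no horizontal step abuts $W$.

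By \eqref{mean}, (G2) fails with probability at most $2\eps M'$.

For (G1), let $V$ be a subwindow of $W$ and let $D\ge M''$. Since $H(V)\ge H(W)$, \eqref{scale} gives
\[
\P_g\bigl(H(V)>D,\ H(W)\le M''\bigr)\le\P_g(H_0>D|V|)-\P_g(H_0>D|W|).
\]
The right side tends to $0$ as $g\to\infty$ and then $D\to\infty$, even if the limit law of $H_0$ has an atom at infinity. Together with the rectangle observation, this shows that on $F\cap\{H(W)\le M''\}$ some separatrix edge abuts $V$, outside an event of probability $o(1)$. Dividing $J$ and $J'$ into many subwindows, we see that on this event the numbers of edges from which $a$ and $b$ are chosen tend to infinity in probability. On the other hand, by \eqref{mean} the number of zeros having an edge of length at most $M'$ has bounded mean. Each zero has three edges, so our uniform choices avoid these zeros w.h.p. This proves \eqref{good}.

On $G$, the following statements hold.
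\begin{enumerate}
\item[(A)] $x+v\in\CC$, and each $H(W_i)\wedge M$ is the same at $x+v$ as at $x$.
\item[(B)] If $H(W)\le M$, then passing from $x$ to $x+v$ increases $H(W)$ by exactly $s$.
\item[(C)] $x-v\in\CC$ if and only if $H(W)>s$.
\end{enumerate}
To see (A) and (B), note that the vertical data are unchanged and that no rectangle becomes narrower. A separatrix segment ending on $\Sigma$ can therefore become shorter only if it starts at a chosen zero. It then loses at most $s$, and stays longer than $M+s$ by (G1). A segment from any other zero gains $s$ each time it abuts $(a,b)$. Now use (G2) and (G3).

For (C), all entries of $v$ are at most $2s$. The only edges of length at most $M'$ with a nonzero entry are separatrix edges abutting $(a,b)$, and for these the entry is $s$. They have length at least $H(W)$, and one of them has length $H(W)$ if $H(W)\le M'$.

{\bf (iv)} \emph{The limit of $H_0$ is finite.} Apply the above to the single route $u\equiv0$ and a unit window, with $t_0=0$, $M=\delta$ and $s=j\delta$. Use \eqref{shift}, \eqref{good} and (B), and let $\eps\to0$. We obtain
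\[
\P_g\bigl(j\delta<H_0\le(j+1)\delta\bigr)\ge e^{-j\delta}\,\P_g(H_0\le\delta)-o(1),\qquad j=0,1,\dots
\]
Summing over $j$, the limit of $H_0$ is finite with probability at least $\delta^{-1}\liminf_g\P_g(H_0\le\delta)$.

By \eqref{scale}, $\P_g(H_0\le\delta)$ is the probability that a window of length $\sqrt\delta$ is reached by a separatrix of depth at most $\sqrt\delta$. If the zero of such a separatrix has no saddle connection of length at most $3\sqrt\delta$, then the separatrix is the only one. Let $\theta$ be the fraction of zeros with no such saddle connection. Counting only these zeros in \eqref{mean} gives
\[
\P_g(H_0\le\delta)\ge\delta\,\E[\theta d/\Area].
\]
By Proposition \ref{prop:rare}(ii), $\liminf_g\E[\theta d/\Area]\to1$ as $\delta\to0$. So $H_0$ is tight.

{\bf (v)} \emph{Conclusion.} Return to the general case. We may now let $M''\to\infty$ in \eqref{good}, which gives $\limsup_g\P_g(F\setminus G)\le2\eps M'$. Take $\psi=\Phi$ in \eqref{shift}, and integrate over $F'$. By (C) on the left and (A) on the right,
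\[
\E[\Phi;\,F,\,H(W)>s]=e^{-s|W|}\,\E[\Phi;\,F]+O(\eps)+o(1).
\]
Let $\eps\to0$.
\end{proof}

\subsection{Convergence to the beta-splitting tree}\label{sec:poisson}

\begin{proof}[Proof of Proposition \ref{prop:poisson}]
Proposition \ref{prop:exp} with $k=1$ shows that every $H(W)$ is asymptotically exponential with rate $|W|$. Partition both sides of a route into windows of length at most $\delta$. By \eqref{mean}, the expected number of points of depth at most $M$ that do not realize the minimum in their window tends to
\[
\sum_W\bigl(M|W|-1+e^{-M|W|}\bigr)=O(\delta).
\]
Except with this small probability, the variables $H(W)\wedge M$ determine the points of depth less than $M$, up to an error $\delta$ in time.

We use induction on $k$. By \eqref{mean} the processes are tight. Consider a subsequential limit $(\Pi_1,\dots,\Pi_k)$, whose first $k-1$ components have the asserted law. By the separation rule, $t_*$ and the part of $\Pi_{u_k}$ up to time $t_*$ are functions of the earlier processes. These functions are almost surely continuous under the limit law. So $\Pi_k$ contains the points that the separation rule prescribes.

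Next apply Proposition \ref{prop:exp} successively to the windows of a partition of $u_k$ after time $t_0$, and let $\delta\to0$ and $M\to\infty$. It follows that on $\{t_*\le t_0\}$, given $\Pi_1,\dots,\Pi_{k-1}$, the part of $\Pi_k$ after $t_0$ is Poisson of unit intensity. Since $t_0$ is arbitrary, the same holds for the part after $t_*$.

We have found inside $\Pi_k$ a process with the asserted joint law. This process has unit intensity. By \eqref{mean} and Fatou's lemma, $\Pi_k$ has at most unit intensity, so it has no other points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By \eqref{mean}, the sum of $e^{-\text{depth}}$ over the points of $\Pi_u$ of depth greater than $M$ has mean $2Te^{-M}$, in every genus. In view of \eqref{small}, the products \eqref{product} can therefore be truncated uniformly in $g$. The limit points almost surely have distinct times, so the truncated products converge. Hence, for a finite family of routes, the matrices $\ga_u(t)$ converge jointly in distribution to those of the limit model, along with the separation times. The same follows for the restriction of the lamination to the leaves crossed by these routes, and for their final intervals $\ga_u(T)(0,\infty)$.

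It remains to see that no leaves are missed. Let $\mathcal K$ be a compact set of geodesics. In the limit model, every individual is reached by a route with rational data. By Proposition \ref{prop:tree}, every open boundary arc contains the closure of the interval of some individual. So there is a finite family of routes for which, with probability as near $1$ as we like, each geodesic of $\mathcal K$ has the closure of a final interval strictly on each of its sides. This is an open condition on the final intervals, so it holds with nearly the same probability for large $g$.

When it holds, every leaf in $\mathcal K$ separates two final leaves. It therefore lies on the path between them in the dual tree, and is crossed by one of the routes. Thus the restricted lamination agrees with the whole lamination on $\mathcal K$. This proves the convergence of $\La_g^0$, on restoring the factor $2d/\Area\to2$.

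The sets in the second assertion are relatively compact, and their boundaries almost surely have zero mass in the limit. So that assertion follows from the first and Proposition \ref{prop:tree}.
\end{proof}

\subsection{The invariant lamination}\label{sec:inv}

We return to the intensity $\frac12\,dt\,ds$ of section \ref{sec:proj}.

\begin{proof}[Proof of Theorem \ref{thmB}]
{\bf (i)} \emph{Formula \eqref{campbell}.} Identify unit tangent vectors of $\HH$ with isometries $\ga$ by means of our fixed vector. Let $d\ga$ be the Haar measure that projects to hyperbolic area. For a measured lamination $\La$, let $\hat\La$ be the measure on tangent vectors given by a leaf from $\La$, arclength along it, and a fair direction. The measure $d\ga$ arises in the same way from $\frac2\pi\,da\,db/(b-a)^2$ on $\{a<b\}$.

The ratio of $\ell_X(\lambda)$ to the area of $X$ is $3/\pi$. Unfolding an integral over a fundamental domain therefore gives, for nonnegative $f$ and $G$,
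\begin{equation}\label{unfold}
\E\bigl[\hat\La_g(f)\,G(\La_g)\bigr]=\frac3\pi\int f(\ga)\,\E\,G(\ga\La_g^0)\,d\ga .
\end{equation}
The case $G=1$ shows that the sequence $\La_g$ is tight. Let $\La$ be a subsequential limit. It is a measured lamination, and it is M\"obius invariant because each $\La_g$ is.

Take $f$ continuous with compact support, and $G$ bounded, continuous and vanishing when $\hat\La(f)$ is large. By Theorem \ref{thmA} we can pass to the limit on both sides of \eqref{unfold}. Monotone convergence removes the cutoff. The law of $\La_{ab}$ does not depend on a choice of tangent vector along $(a,b)$, so we obtain \eqref{campbell}, with constant $\frac3\pi\cdot\frac2\pi$.

{\bf (ii)} \emph{The triangles.} Whenever an interval $(a,b)$ splits at $x$ in the copy of $\FF$ under some leaf, we get a complementary ideal triangle $(a,x,b)$ of $\La$. Let $\La_{axb}$ consist of three independent copies of $\FF$ beyond the sides of this triangle. We claim that for $G\ge0$, summing over these triangles,
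\begin{equation}\label{triangle}
\E\sum G(a,x,b,\La)=\frac3{\pi^2}\iiint_{a<x<b}\E\,G(a,x,b,\La_{axb})\,\frac{da\,dx\,db}{(b-a)(x-a)(b-x)} .
\end{equation}

Fix $f>0$ integrable with respect to $da\,db/(b-a)^2$. For a leaf $\ell'$, let $N(\ell')$ be the integral of $f$ against $\La$ over the leaves whose intervals strictly contain that of $\ell'$. This is finite. It is positive for the outer sides $\ell'=(a,b)$ of our triangles. It is also positive for $\La$-almost every $\ell'$, by \eqref{campbell}, because the outer copy of $\FF$ never loses the point $\infty$.

Multiply each term on the left of \eqref{triangle} by
\[
1=N(\ell')^{-1}\int_{\ell\supsetneq\ell'}f(\ell)\,\La(d\ell),
\]
and apply \eqref{campbell} to $\ell$. The sum now runs over the Poisson points of a copy of $\FF$ under $\ell$. The Mecke formula replaces it by an integral against $\La(d\ell')$ and the kernel \eqref{kernel}, with fresh independent copies of $\FF$ under $(a,x)$ and $(x,b)$. The factor $N(\ell')$ is unaffected, since it depends only on what lies outside $\ell'$. We can therefore integrate $\ell$ out again. Applying \eqref{campbell} to $\ell'$ then gives \eqref{triangle}.

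{\bf (iii)} \emph{The triangles fill the plane.} Give triangles the invariant measure
\[
\frac{da\,dx\,db}{(b-a)(x-a)(b-x)} .
\]
Mark a side, and on it the foot of the perpendicular from the opposite vertex. By \eqref{kernel}, the marked triangle is described by a geodesic with measure $da\,db/(b-a)^2$, one of its two sides, and a point on it with measure arclength. So the marked points have density $2\cdot\frac\pi2=\pi$ per unit area, and the triangles have density $\pi/3$. An ideal triangle has area $\pi$. By \eqref{triangle}, the expected number of our triangles containing a given point of $\HH$ is
\[
\frac3{\pi^2}\cdot\frac\pi3\cdot\pi=1 .
\]
The triangles are disjoint, so they almost surely cover almost every point. Hence $\La\ne0$ almost surely, and it has no other complementary regions. By \eqref{triangle}, given the triangle containing a fixed point, the three half-planes beyond it contain independent copies of $\FF$. The triangles thus have the three properties that characterize the triangulation of \cite{CW}.

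{\bf (iv)} \emph{Uniqueness.} Let $\La$ be almost surely nonzero and satisfy \eqref{campbell}. With $f$ as in (ii),
\[
\E\,G(\La)=\E\int\frac{f(\ell)\,G(\La)}{\La(f)}\,\La(d\ell),
\]
and \eqref{campbell} determines the right side. So all subsequential limits have the same law.
\end{proof}

\subsection{The fringe}\label{sec:fringe}

\begin{proof}[Proof of Theorem \ref{thmC}]
Fix $R>0$. In $\La$, look for an interval $J\ni0$ of length at most $R$ that is one of the two pieces of a split interval of length greater than $R$. There is at most one. By \eqref{triangle}, the probability that it exists and has length in $dy$ is
\begin{equation}\label{over}
\frac6{\pi^2}\,dy\int_R^\infty\frac{dz}{z(z-y)}=-\frac6{\pi^2}\log\Bigl(1-\frac yR\Bigr)\frac{dy}y,\qquad0<y<R .
\end{equation}
This has total mass $1$. Moreover \eqref{triangle} shows that, given the length, $0$ is uniformly placed in $J$, and the lamination under $J$ is a copy of $\FF$.

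Now consider the interval containing $U$ in the construction of $\FF$. By \eqref{kernel}, its length is multiplied by a factor in $dy$ at rate $dy/(1-y)$. So minus its log-length is a driftless subordinator whose L\'evy measure has tail $-\log(1-e^{-r})$ and mean $\pi^2/6$. By the renewal theorem \cite{BHS}, its overshoot over a high level converges in distribution, and the limit density is this tail divided by the mean.

After the map $x\mapsto n(x-U)$, the first interval around $0$ of length at most $R$ therefore has the limit length law \eqref{over}. Again $0$ is uniform in it, and it contains a fresh copy of $\FF$. The other $n-1$ sample points converge to a rate one Poisson process. So the laminations and the induced trees converge inside this interval. Finally, $J/R$ has a law that does not depend on $R$, so $J$ contains any given bounded set with probability tending to $1$ as $R\to\infty$. Both assertions follow, using Proposition \ref{prop:tree}.
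\end{proof}

\section{Other directions}

Our theorems average over the hyperbolic surface. We conjecture that this is unnecessary: if $X_g$ is any sequence of closed surfaces whose injectivity radius at a uniform point tends to infinity in probability, then a Thurston-random lamination of $X_g$ of length $12g-12$ should converge locally to $\La$. The method above does not prove this, because the insertion in section \ref{sec:insert} changes the hyperbolic metric as well as the lamination.

In Theorem \ref{thmA} the sample size is fixed while $g\to\infty$. The results on heights in \cite{AP,AJ4,CMS,Ma1,Ma2} then describe the dual tree as $n\to\infty$ afterwards. It would be interesting to know how fast $n$ may grow with $g$ before the sample detects that the surface is closed.

\begin{thebibliography}{99}

\bibitem{Agg} A. Aggarwal, Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials, \emph{Invent. Math.} 226 (2021), 897--1010.

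\bibitem{Ald} D. Aldous, Probability distributions on cladograms, in \emph{Random Discrete Structures}, IMA Vol. Math. Appl. 76, Springer, 1996, 1--18.

\bibitem{AJ2} D. Aldous and S. Janson, The critical beta-splitting random tree II: Overview and open problems, arXiv:2303.02529.

\bibitem{AJ3} D. Aldous and S. Janson, The critical beta-splitting random tree III: The exchangeable partition representation and the fringe tree, arXiv:2412.09655.

\bibitem{AJ4} D. Aldous and S. Janson, The critical beta-splitting random tree IV: Mellin analysis of leaf height, \emph{Electron. J. Probab.} 30 (2025), 1--39.

\bibitem{AJL} D. Aldous, S. Janson and X. Li, The harmonic descent chain, \emph{Electron. Commun. Probab.} 29 (2024), paper 77.

\bibitem{AP} D. Aldous and B. Pittel, The critical beta-splitting random tree I: Heights and related results, \emph{Ann. Appl. Probab.} 35 (2025), 158--195.

\bibitem{BHS} J. Bertoin, K. van Harn and F. W. Steutel, Renewal theory and level passage by subordinators, \emph{Statist. Probab. Lett.} 45 (1999), 65--69.

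\bibitem{Bon} F. Bonahon, Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form, \emph{Ann. Fac. Sci. Toulouse Math.} (6) 5 (1996), 233--297.

\bibitem{BRV} L. Bowen, K. Rafi and H. Vallejos, Benjamini--Schramm limits of high genus translation surfaces, preprint, 2025.

\bibitem{BCM} A. Brandenberger, B. Chin and E. Mossel, Asymptotics for the harmonic descent chain and applications to critical beta-splitting trees, arXiv:2505.24821.

\bibitem{BL} T. Budzinski and B. Louf, Local limits of uniform triangulations in high genus, \emph{Invent. Math.} 223 (2021), 1--47.

\bibitem{CMS} Y. Chorbadzhiyska, M. Minchev and M. Savov, Asymptotics for beta-splitting trees via homogeneous fragmentations and meromorphic potential theory, arXiv:2608.18320.

\bibitem{CW} N. Curien and W. Werner, The Markovian hyperbolic triangulation, \emph{J. Eur. Math. Soc.} 15 (2013), 1309--1341.

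\bibitem{HZ} J. Harer and D. Zagier, The Euler characteristic of the moduli space of curves, \emph{Invent. Math.} 85 (1986), 457--485.

\bibitem{Ma1} H. Ma, Extremal separation times and clade-count dynamics in fragmentation trees: a freezing transition, arXiv:2609.14325.

\bibitem{Ma2} H. Ma, The height of discrete-time critical beta-splitting trees, arXiv:2609.14329.

\bibitem{MS} H. Masur and J. Smillie, Hausdorff dimension of sets of nonergodic measured foliations, \emph{Ann. of Math.} 134 (1991), 455--543.

\bibitem{Mir1} M. Mirzakhani, Ergodic theory of the earthquake flow, \emph{Int. Math. Res. Not.} (2008), rnm116.

\bibitem{Mir2} M. Mirzakhani, Growth of the number of simple closed geodesics on hyperbolic surfaces, \emph{Ann. of Math.} 168 (2008), 97--125.

\bibitem{SB} Y. S\"ozen and F. Bonahon, The Weil--Petersson and Thurston symplectic forms, \emph{Duke Math. J.} 108 (2001), 581--597.

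\bibitem{Thu} W. Thurston, Minimal stretch maps between hyperbolic surfaces, arXiv:math/9801039.

\bibitem{Vee1} W. Veech, Gauss measures for transformations on the space of interval exchange maps, \emph{Ann. of Math.} 115 (1982), 201--242.

\bibitem{Vee2} W. Veech, Siegel measures, \emph{Ann. of Math.} 148 (1998), 895--944.

\end{thebibliography}

\end{document}
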